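\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\Qbar{\overline{\Q}}\def\GL{\mathrm{GL}}\def\Hom{\mathrm{Hom}}
\def\p{\mathfrak p}\def\q{\mathfrak q}\def\W{\mathcal W}
\def\PI{\boldsymbol\pi}\def\half{\tfrac12}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[Factorization of periods in singular weights]{Factorization of periods and Deligne's formula in singular weights over CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Grobner, Harris and Lin factor the periods of holomorphic forms on unitary groups into periods of coherent cohomology classes on ball quotients, for very regular weights and under an archimedean hypothesis. We extend the factorization, up to algebraic numbers, to all weights and signatures, including singular weights, where the forms generate limits of discrete series. In the lowest and highest degree the Petersson norm is a product of local periods and of one further factor, given by a non-critical Asai value. The same local periods give the central values of Rankin--Selberg $L$-functions, for factors that need not be cohomological. We also extend Deligne's formula at $s=1$ to tensor products without critical values.
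\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section*{Introduction}
The work of Grobner, Harris and Lin \cite{GHL} on Deligne's conjecture for tensor products of automorphic motives rests on a factorization of periods \cite[Theorems 5.6, 5.8]{GHL}. It is proved for $(n+4)$-regular cuspidal representations of $\GL_n$, assuming the rationality of certain archimedean integrals. Januszewski \cite{Ja} has since computed these integrals for discrete series of $U(n-1,1)$, and deduced the factorization over imaginary quadratic fields under regularity and further hypotheses. Lin \cite{Lin} factors holomorphic periods over the archimedean places for $5$-regular weights.

Coherent cohomology also contains representations with singular infinitesimal character. Their conjectural motives have Hodge numbers at most $2$, as abelian surfaces do. We prove the factorization in this whole range.

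Let $F/F^+$ be a CM-extension, $d=[F^+:\Q]$, with a fixed CM-type. A \emph{parameter} is an isobaric sum $\Pi$ of distinct, tempered, conjugate self-dual cuspidal representations of general linear groups over $F$, which at each archimedean $v$ is induced from characters $(z/\bar z)^{a_{v,i}}$, $a_{v,1}\ge\dots\ge a_{v,n}$. We require one of two \emph{parities}: all exponents lie in $\Z$ and all summands are conjugate-orthogonal, or all exponents lie in $\half+\Z$ and all summands are conjugate-symplectic. We call $\Pi$ \emph{regular} if no exponent is repeated at any place. We call it \emph{coherent} if none occurs more than twice at a place and $\Pi$ is flexible in the sense of \S\ref{packets}. For regular cuspidal $\Pi$, flexibility is the descent hypothesis of \cite{GHL}. For cuspidal $\Pi$ it holds if $n$ is odd, or if $\Pi$ is square-integrable at a non-split finite place.

The archimedean component of a descent $\pi$ of $\Pi$ to a unitary group is given by signs $\delta_{v,i}$. Equal exponents carry opposite signs. We call $\pi$ \emph{lower} (resp.\ \emph{upper}) if all such ties are ordered $(-,+)$ (resp.\ $(+,-)$). These are the members of the packet which contribute to the cohomology of a given vector bundle in the lowest (resp.\ highest) degree. Discrete series are both lower and upper. Let $Q(\pi)$ be the normalized Petersson norm of an arithmetic form in $\pi$, see \S\ref{periods}. We write $\sim$ for equality modulo $\Qbar^\times$ and $\PI=3.14\ldots$; all $L$-functions are partial.

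\begin{thm}\label{main}
To each coherent parameter $\Pi$ and each archimedean $v$ one can attach a function $t\mapsto P_v(\Pi,t)\in\C^\times/\Qbar^\times$, locally constant on $\mathbb R\smallsetminus\{a_{v,1},\dots,a_{v,n}\}$ and multiplicative in isobaric sums, with the following properties.
\begin{enumerate}
\item[(a)] Let $\Pi'$ be coherent of the opposite parity, of rank $n'$, with exponents $b_{v,j}$. Then $L(\half,\Pi\times\Pi'^\vee)=0$ or
\[L(\half,\Pi\times\Pi'^\vee)\sim\PI^{dnn'/2}\prod_v\Big(\prod_jP_v(\Pi,b_{v,j})\prod_iP_v(\Pi',a_{v,i})\Big).\]
\item[(b)] For every lower descent $\pi$ of $\Pi$, on a unitary group of any signature,
\[Q(\pi)\sim\PI^{-dn(n+1)/2}L(1,\Pi,\mathrm{As}^{(-1)^n})\prod_{v,i}P_v(\Pi,a_{v,i}-\half\delta_{v,i})^{-1}.\]
\item[(c)] If $\Pi$ is regular, $P_v(\Pi,-\infty)\sim P_v(\Pi,+\infty)^{-1}$ is the CM-period $p_v(\xi_\Pi)$ of its central character.
\end{enumerate}
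\end{thm}

Write $P_v^{(i)}$ for the value of $P_v(\Pi,t)$ when exactly $i$ exponents exceed $t$. Then (a) is the automorphic form of Deligne's formula in \cite{GHL}, the split indices counting how often each $P_v^{(i)}$ occurs. If $t$ is an exponent, define $P_v(\Pi,t)$ as the geometric mean of the two adjacent values, and put
\[\mathcal R(\Pi)=\PI^{-dn(n+1)/2}L(1,\Pi,\mathrm{As}^{(-1)^n})\prod_{v,i}P_v(\Pi,a_{v,i})^{-1}.\]

\begin{cor}\label{fact}
With the upper sign for lower $\pi$, and the lower sign for upper $\pi$,
\[Q(\pi)\sim\mathcal R(\Pi)^{\pm1}\prod_v\ \prod_{a_{v,i}\ \mathrm{simple}}\big(P_v^{(i)}/P_v^{(i-1)}\big)^{-\delta_{v,i}/2}.\]
If $\Pi$ is regular, then $\mathcal R(\Pi)\sim1$ and $Q(\pi)\sim\prod_v\big(P_v^{(0)}\prod_{\delta_{v,i}=-}P_v^{(i)}/P_v^{(i-1)}\big)$.
\end{cor}

For holomorphic $\pi$, the last formula identifies the $P_v^{(i)}$ with the local arithmetic automorphic periods. For ball quotients it is the factorization of \cite{GHL} modulo $\Qbar^\times$, with no condition on the weight and no archimedean hypothesis. In singular weight the Asai value is not critical. Corollary \ref{fact} says that this produces exactly one new invariant, common to all unitary groups and all vector bundles. It gives a formula for tensor products with a non-zero middle Hodge component, which are excluded in \cite{GHL}.

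\begin{cor}\label{noncrit}
Let $\Pi,\Pi'$ be regular and cuspidal with $\Pi\boxplus\Pi'$ coherent; they may have exponents in common. Let $\pi$ and $\pi^+$ be a lower and an upper descent of $\Pi\boxplus\Pi'$ with the same signs at the simple exponents. Then
\[L(1,\Pi\times\Pi'^\vee)\sim\PI^{dnn'}\prod_v\Big(\prod_jP_v(\Pi,b_{v,j})\prod_iP_v(\Pi',a_{v,i})\Big)\cdot\big(Q(\pi)/Q(\pi^+)\big)^{1/2}.\]
\end{cor}

By Oh's coherent version \cite{Oh} of the Prasanna--Venkatesh conjecture, the last factor should be a Beilinson regulator. We do not prove this. Nor do we prove Galois equivariance: our relations hold over $\Qbar$, whereas those of \cite{GHL} are stated over number fields. The intermediate degrees, and (c) for singular cuspidal $\Pi$, also remain open.

\subsection*{About the proofs}
As in \cite{H14,GHL}, we combine cup products with the Ichino--Ikeda formula. The partner of $\pi$ in a cup product is in general a limit of discrete series, and the Burger--Sarnak method cannot produce it. We build it as a sum of many very regular representations of large rank. We then bring $\pi$ to the same rank by an absolutely convergent Eisenstein series, which requires no further non-vanishing of central values. The resulting relation contains an unknown constant, which cancels when $\Pi$ is compared with a sum of characters having the same exponents. The use of such cross-ratios is borrowed from Chen \cite{Ch}. For sums of characters we need an archimedean integral for limits of discrete series of any signature. For discrete series, such integrals are treated in \cite{Ja} and in a manuscript of Xue reported in \cite[\S1.6]{Ja2}.

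\numberwithin{equation}{section}
\section{Preliminaries}
\subsection{Notation}
The group $\C^\times/\Qbar^\times$ is a $\Q$-vector space. We write it additively, with $[z]$ the class of $z$. From now on parameters are denoted $A,B,D$. The \emph{type} of $A$ is the family of its multisets of exponents. We call $A$, of rank $n$, \emph{proper} if its exponents lie in $\frac{n-1}2+\Z$. This can be arranged by twisting with a fixed conjugate self-dual character $\eta$ whose exponents are $\half$.

A pair $(A,B)$ of opposite parities and ranks $n,n'$ is \emph{non-vanishing} if $L(\half,A\times B^\vee)\ne0$. For such pairs, resp.\ for proper $A$, put
\[\ell(A,B)=[\PI^{-dnn'/2}L(\half,A\times B^\vee)],\qquad \as(A)=[\PI^{-dn(n+1)/2}L(1,A,\mathrm{As}^{(-1)^n})].\]
For coherent parameters the unramified Euler factors are algebraic by \S\ref{periods}, so the set of omitted places is irrelevant. The symbol $\ell$ is bi-additive, and $\ell(A,B)=\ell(B,A)=\ell(A^\vee,B^\vee)$.

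\subsection{Packets}\label{packets}
At a non-split place $v$, the component group of $A_v$ is the $\mathbb F_2$-space on the irreducible constituents which are conjugate self-dual of the sign of $A$. The \emph{odd part} of $A_v$ is the sum of those of odd multiplicity. A \emph{label} of $A=\boxplus_jA_j$ is a family $x=(x_v)_{v<\infty}$ of characters of the component groups, almost all trivial. Its \emph{sign vector} is $(\prod_vx_v(\text{odd part of }A_{j,v}))_j$. We call $A$ \emph{flexible} if every sign vector occurs.

For proper $A$, the descents with a given archimedean component, on the groups $U(V)$ for varying hermitian spaces $V$, correspond to the labels with one prescribed sign vector. They are cuspidal and tempered and have multiplicity one \cite{KMSW,AGIKMS}.

An auxiliary cuspidal parameter is \emph{fresh} if it is irreducible and ramified at an inert place where all parameters chosen before are unramified. Adding a fresh summand preserves flexibility.

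\subsection{Coherent cohomology and periods}\label{periods}
A \emph{signed type} $\lambda=(a_{v,i},\delta_{v,i})$ is a proper type with signs, opposite at equal exponents. We often drop $v$. Let $V$ be a hermitian space whose real forms are $\mathrm{diag}(\delta_i)$. An orthogonal basis of $V$ gives $\Qbar$-structures on the maximal compact subgroup $K$, its representations, and $\p^\pm$. We use the Shimura datum of \cite[\S3.1]{GHL}, trivial on negative lines, oriented so that $\p^+=\Hom(V^+,V^-)$. Put $\q=\mathfrak k_\C\oplus\p^-$.

Let $\pi_\lambda$ be the discrete series or non-degenerate limit with Harish-Chandra parameter $a$ and positive roots $e_i-e_j$, $i<j$. Its minimal $K$-type $\mu_\lambda$ has highest weight $a+\rho-2\rho_c$. Its dual is $\pi_{\lambda^\vee}$, where $\lambda^\vee$ is obtained by negating the exponents and reversing the order. Let $\W_\lambda$ have highest weight $a-\rho_c+\rho(\p^+)$. Then $H^*(\q,K;\pi_\lambda\otimes\W_\lambda^\vee)$ is a line, in degree
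\[k=\deg\lambda=\textstyle\sum_v\#\{i<j:\delta_{v,i}=+,\ \delta_{v,j}=-\},\]
spanned by the projection $\wedge^k\p^-\otimes\W_\lambda\to\mu_\lambda$. The only other members of the packet with cohomology in $\W_\lambda^\vee$ arise by reordering ties \cite{H90}.

The cohomology of the canonical extension of $[\W_\lambda^\vee]$ is defined over $\Qbar$ \cite{H90}. It is the $(\q,K)$-cohomology of the space of automorphic forms \cite{Su}. Forms with the Hecke eigenvalues of a parameter are cuspidal. So if $\pi$ is a lower or upper descent of $A$, then $\pi_f$ occurs once in degree $k$ and acquires a $\Qbar$-structure. By Serre duality the subcanonical extension gives the same space. We call $f$ \emph{arithmetic} if it is the value of a rational cocycle at an algebraic vector. We use Tamagawa measures. The invariant hermitian forms on $\mu_\lambda$ and $\pi_f$ are algebraic up to a scalar, so $[\langle f,f\rangle]$ is the same for all arithmetic $f\ne0$.

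For a character $\chi$ with integral exponents, define $\gamma_v(\chi)=[p_v(\chi)]$ by $[\langle f,f\rangle]=-2\gamma_v(\chi)$ on a line which is positive at $v$ only. This is additive in $\chi$, and we extend it to both parities by $\gamma_v(\chi)=\half\gamma_v(\chi^2)$. Write $\gamma_v(A)$ for its value on the central character, and set
\[[Q(\pi)]=q(\pi)=[\langle f,f\rangle]+\textstyle\sum_v\gamma_v(A),\qquad w(\pi)=q(\pi)-\as(A).\]
Shimura's monomial relations and his theorem on Hecke $L$-values \cite{Sh} take the form
\begin{equation}\label{CM}
q(\pi)=-\sum_v\delta_v\gamma_v(A),\qquad[\PI^{-ds_0}L(s_0,\chi)]=\sum_v\sgn(a_v)\gamma_v(\chi).
\end{equation}
In the first formula $V$ is definite of sign $\delta_v$ at each $v$. In the second, $\chi$ has exponents $a_v\ne0$, $s_0\in\{\half,1\}$ is congruent to them modulo $\Z$, and the $L$-value is non-zero.

The trace of the top power of the Chern class of the canonical bundle is rational, and its Chern form is an algebraic invariant tensor. Hence the Serre pairing is given, up to $\Qbar^\times$, by integration against Tamagawa measure. In particular
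\begin{equation}\label{Serre}q(\pi^\vee)=-q(\pi).\end{equation}

\subsection{Bessel periods}\label{GGP}
Let $A,B$ be proper of opposite parities and let $e\in F^{+,\times}$. Consider spaces $V,V'$ with $V$ Witt equivalent to $V'\oplus\langle e\rangle$. At each place exactly one pair $(\pi_v,\sigma_v)$ in the two packets is \emph{distinguished}, meaning that $\pi_v\otimes\sigma_v^\vee$ has a Bessel functional. The functional is unique up to a scalar, and its absolute square is the regularized integral $\alpha_v$ of matrix coefficients. For Whittaker data depending only on $e$, the labels are the root numbers $\varepsilon(\,\cdot\otimes B_v^\vee)$ and $\varepsilon(A_v\otimes\,\cdot^\vee)$, which depend only on the odd parts of $B_v$ and $A_v$ respectively. See \cite{GGP,BP,Xue}. At a real place the rule reads:
\begin{equation}\label{rule}
\parbox{.85\textwidth}{List the exponents of $A$ and $B$ together in decreasing order. An exponent preceded by $j$ others has sign $(-1)^j\sgn e$ if it belongs to $A$, and $-(-1)^j\sgn e$ if it belongs to $B$.}
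\end{equation}
If $(A,B)$ is non-vanishing, the distinguished pair $(\pi,\sigma)$ is automorphic. Whenever it is automorphic, the global Bessel period of $f\in\pi$, $f'\in\sigma^\vee$ satisfies \cite{BCZ,BPC}
\begin{equation}\label{II}
\frac{|\mathcal B(f,f')|^2}{\langle f,f\rangle\langle f',f'\rangle}\in\Qbar^\times\cdot\frac{\PI^{dN(N+1)/2}L(\half,A\times B^\vee)}{L(1,A,\mathrm{As}^\pm)L(1,B,\mathrm{As}^\mp)}\prod_{v\in S}\alpha_v .
\end{equation}
Here $N$ is the larger rank, $S$ is large, $\alpha_v$ is evaluated on unit vectors, and compact open subgroups have rational volume.

At finite places $\alpha_v$ is algebraic on algebraic vectors (cf.\ \cite[\S4.1]{GHL} in corank one). Indeed, it is an absolutely convergent integral over a semi-algebraic set on which the additive character takes finitely many values. By Casselman's asymptotics, matrix coefficients are piecewise exponential polynomials with algebraic data in the Cartan coordinates. By \cite{De}, so are the volumes of the corresponding strata. A convergent sum of such terms is algebraic.

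\section{Archimedean calculations}
\subsection{Links}
Let $\lambda=(a_i,\delta_i)_{i\le n}$ be lower and let $\lambda'$ be upper of rank $n-1$. At a real place, $\lambda\to\lambda'$ is a \emph{link of the first kind} if $\delta_n=+$, $\lambda'=(b_i,\delta_i)_{i<n}$, and
\[b_i=a_i+\half\quad(\delta_i=-),\qquad a_i>b_i>a_{i+1}\quad(\delta_i=+).\]
Links of the \emph{second kind} are obtained by negating all exponents and signs and reversing the order; they omit a first sign $\delta_1=-$. This symmetry comes from $g\mapsto\bar g$, $V\mapsto-V$, which preserves $\p^\pm$. So local statements need only be proved for the first kind. A global link is a link of either kind at each real place. For a link, $e$ denotes an element of $F^{+,\times}$ which is positive exactly at the places of the first kind. Links obey \eqref{rule}.

Let $G'\subset G$ be the two real groups, and $\mu=\mu_\lambda$, $\mu'=\mu_{\lambda'}$. The degrees of $\lambda$ and $\lambda'$ agree, and the branching law for $K'\subset K$ gives $\W_{\lambda'}\subset\W_\lambda$. The composite
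\begin{equation}\label{tensor}
\mu'\to\wedge^k\p'^-\otimes\W_{\lambda'}\to\wedge^k\p^-\otimes\W_\lambda\to\mu
\end{equation}
is non-zero. Indeed, the highest vector of $\mu'$ is a pure tensor whose first factor is the product of the positive root vectors in $\p^-$. This factor is a $K$-highest vector, and the Cartan product of two non-zero vectors is non-zero. We regard $\mu'$ as a subspace of $\mu$, where it has multiplicity one. Let $u\in\mu$ and $u'\in\mu'$ be algebraic highest vectors of norm one.

\subsection{The local integral}
\begin{prop}\label{arch}
Let $\lambda\to\lambda'$ be a link, and give $G'$ a measure with algebraic formal degrees. Then
\[\alpha=\int_{G'}\langle\pi_\lambda(h)u',u'\rangle\overline{\langle\pi_{\lambda'}(h)u',u'\rangle}\,dh\in\Qbar^\times.\]
\end{prop}
\begin{proof}
Let $\Omega_n$ be the cone of positive hermitian matrices, $\Delta_i$ the upper left minors, and $f_\lambda=\prod_i(\Delta_i/\Delta_{i-1})^{-a_i-\rho_i}$. Define an operator $\Psi_\lambda(x)\ge0$ on $\mu$ by
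\[\langle\Psi_\lambda(x)y,y\rangle=\dim\mu\int_Kf_\lambda(kxk^*)\,|\langle ky,u\rangle|^2dk\qquad(x\in\Omega_n).\]
For $x\in G\cap\Omega_n$ this is the compression of $\pi_\lambda(x)$ to $\mu$. That is Flensted-Jensen's formula \cite{FJ}; Sun \cite{Sun} proves it for bottom layers of cohomologically induced modules, which include the limits. The integrand is a density on the flag variety of $K_\C$. Hence $\Psi_\lambda(kxk^*)=(k^*)^{-1}\Psi_\lambda(x)k^{-1}$ for $k\in K_\C$. We may also integrate over the upper unipotent group $N_K\subset K_\C$ instead of $K$, at the cost of a factor in $\PI^{-\dim N_K}\Q^\times$. Dimensions here are complex.

By Schur orthogonality for $K'$, $\alpha$ is a positive rational multiple of the integral of $T(x)=\mathrm{tr}_{\mu'}(\Psi_\lambda(x)\Psi_{\lambda'}(x^{-1}))$ over $G'/K'=G'\cap\Omega_{n-1}$. The function $T\ge0$ is $K'_\C$-invariant on $\Omega_{n-1}$. By the integration formula of \cite{FJ} we may integrate over $K'_\C\backslash\Omega_{n-1}$ instead. Let $N'$ be the upper unipotent group of $\GL_{n-1}(\C)$. Unfolding $\Psi_{\lambda'}$ gives
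\begin{equation}\label{unf}
\alpha\sim c\int_{N_{K'}\backslash N'}\langle\Psi_\lambda(\nu\nu^*)u',u'\rangle\,d\nu,
\end{equation}
where $c$ depends only on the signs and the measure. Apply the same calculation to the $L^2$-norm of a coefficient of a discrete series of $G'$. The Gindikin--Karpelevich formula then gives $c\,\PI^{\dim N'-\dim N_{K'}}\sim1$.

Let $I=\{i<n:\delta_i=+\}$. On $N_K=\C^I\rtimes N_{K'}$, the function $\langle ku',u\rangle$ is a non-zero algebraic multiple of $\prod_{i\in I}z_i^{m_i}$, where $m_i=a_i-b_i-\half$, as one sees from its weight. So \eqref{unf} becomes $\alpha\sim\PI^{-\dim N'-|I|}J_I$, with
\[J_I=\int_{N'}\int_{\C^I}f_\lambda(gg^*)\prod_{i\in I}|z_i|^{2m_i}\,dz\,d\nu,\qquad g=\begin{pmatrix}\nu&z\\0&1\end{pmatrix}.\]
For $I=\{1,\dots,n-1\}$ and real parameters, this is the open orbit integral of the spherical vectors in principal series of $\GL_n(\C)\times\GL_{n-1}(\C)$. It equals the Rankin--Selberg integral times a product of $\gamma$-factors \cite{LLSS}, and the Rankin--Selberg integral is given by Stade's formula \cite{IM}. The result is
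\[J_{\{1,\dots,n-1\}}=\PI^{n(n-1)/2}\,\frac{\prod_{i\le j}\Gamma(a_i-b_j+\half)\prod_{i>j}\Gamma(b_j-a_i+\half)}{\prod_{i<j}\Gamma(a_i-a_j+1)\prod_{i<j}\Gamma(b_i-b_j+1)};\]
the constant is fixed by the case $m=0$, which is again the Gindikin--Karpelevich formula. Since $1,|z_i|^2\le\Delta_i(gg^*)$, the integrand decreases in each of $a_i-b_i$ and $b_i-a_{i+1}$. By Landau's lemma the formula therefore holds whenever the arguments in the numerator are positive.

For a link, all arguments are positive integers, except $m_i+1=0$ for $i\notin I$. Divide by $\prod_{i\notin I}\PI\,\Gamma(m_i+1)$ and let these $m_i$ decrease to $-1$. The measure $|z|^{2m}dz/\PI\Gamma(m+1)$ tends to the Dirac measure. No mass escapes to infinity: by the same formula, the quotient stays bounded if the integrand is multiplied by a small positive power of the proper function $\prod_i\Delta_i(gg^*)$. So the limit is $J_I$, and $J_I\in\PI^{\dim N'+|I|}\Q_{>0}$.
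\end{proof}

\subsection{Induced representations}
A \emph{padding} of a lower type $\lambda$ is a signed type $\tilde\lambda$ obtained by adding, at each place, $r$ \emph{blocks} $(c_j+s,-),(c_j-s,+)$. Here $0<s\in\half\Z$, and the intervals $[c_j-s,c_j+s]$ are disjoint from each other and from the exponents of $\lambda$. For $\pi'$ in the archimedean packet of $\pi_\lambda$, on the same group, let $I(\pi')$ be normalized induction from $\pi'$ and the characters $(z/\bar z)^{c_j}(z\bar z)^s$.

\begin{lem}\label{ind}
\begin{enumerate}
\item $\pi_{\tilde\lambda}$ is a submodule of $I(\pi_\lambda)$. For $j\le\deg\tilde\lambda$, the space $\Hom_K(\wedge^j\p^-\otimes\W_{\tilde\lambda},I(\pi'))$ vanishes unless $j=\deg\tilde\lambda$ and $\pi'=\pi_\lambda$. It is then spanned by the cocycle of $\pi_{\tilde\lambda}$.
\item If $\tilde\lambda\to\lambda'$ is a link, every non-zero continuous $G'$-map $I(\pi_\lambda)\to\pi_{\lambda'}$ of smooth representations is non-zero on $\pi_{\tilde\lambda}$.
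\end{enumerate}
\end{lem}
\begin{proof}
We work at one place. The standard module $I(\pi')$ is cohomologically induced, in the weakly good range, from $L=U(1,1)^r\times U(1)^n$ \cite[Ch.\ XI]{KV}. The inducing module on each $U(1,1)$ is a principal series with two discrete series as submodules and a finite-dimensional quotient. Exactness of the induction gives the first assertion.

Let $\kappa$ be the padded type of $\pi'$, let $\mathfrak u$ be the nilradical used in the induction, and let $\beta_j\in\Delta(\p^+)$ be the positive roots of $L$. The $K$-types of $I(\pi')$ have highest weights $\mu_\kappa+\sum z_j\beta_j+$(a sum of roots of $\mathfrak u$). Those of $\wedge^*\p^-\otimes\W_{\tilde\lambda}$ have highest weights $\mu_\kappa-(a_\kappa-a_{\tilde\lambda})-\sum_{\beta\in T}\beta$. Here $T$ is a set of $\kappa$-positive non-compact roots, and the difference $a_\kappa-a_{\tilde\lambda}$ of Harish-Chandra parameters is a sum of $\kappa$-positive roots. Evaluate on a central element of $\mathrm{Lie}\,L$ which is positive on $\mathfrak u$. A common $K$-type forces $a_\kappa=a_{\tilde\lambda}$ and $T\subset\{\beta_j\}$, and it then lies in degree $\deg\kappa+|T|$. As $\tilde\lambda$ is lower and $\mu_{\tilde\lambda}$ has multiplicity one, (1) follows.

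For (2), it suffices to show that no other composition factor $J$ has a non-zero map to $\pi_{\lambda'}$. For tempered $J$ this is the uniqueness in \S\ref{GGP}. Otherwise $J$ is induced from the finite-dimensional quotient in some block, and we argue as in \cite{KS}. Let $x$ be a simple entry of the infinitesimal character of $J$, and let $J^+\subset J\otimes\C^{n+2r}$ be the summand in which $x$ is raised by $1$. Using the $G'$-fixed vector of $\C^{n+2r}$ we obtain $G'$-maps $J\to J^+\to J$. By the Capelli identity, their composite is the central element of $U(\mathfrak g')$ which acts on $\pi_{\lambda'}$ by
\[\prod_j(x+\half-b_j)\Big/\prod_{x'\ne x}(x-x'),\]
where $x'$ runs over the other entries. No $b_j$ lies inside a block. So a non-zero map $J\to\pi_{\lambda'}$ survives while we raise the lower entry of the block, step by step, until it meets the upper one. But the last translation kills the finite-dimensional module, and hence the translate of $J$. This is a contradiction.
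\end{proof}

\section{Two period relations}
\subsection{Cusp forms}
Let $\lambda\to\lambda'$ be a link and $V=V'\oplus\langle e\rangle$. Restrict a rational class of type $\lambda$, in the cohomology of the canonical extension, to the Shimura variety of $U(V')\times U(\langle e\rangle)$. Pair it with rational classes in a cuspidal $\sigma^\vee$ of type $\lambda'^\vee$ and in the character of $U(\langle e\rangle)$ which makes the product of the central characters trivial. The pairing is algebraic and is computed by an integral \cite{H90,H14}. By \eqref{tensor} we obtain
\begin{equation}\label{cup}
f_0(1)\int_{[U(V')]}f(h)f'(h)\,dh\in\Qbar
\end{equation}
for the corresponding arithmetic forms $f,f',f_0$, where $f$ and $f'$ have archimedean components $u'$ and $\bar u'$. The form $f$ need not be cuspidal.

\begin{prop}\label{plain}
Let $(A,B)$ be a non-vanishing pair whose types underlie a link $\lambda\to\lambda'$. The distinguished pair has signed types $\lambda,\lambda'$, and
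\[w(\pi)+w(\sigma^\vee)+\ell(A,B)+\sum_v\sgn_v(e)\big(\gamma_v(A)-\gamma_v(B)\big)=0.\]
\end{prop}
\begin{proof}
The first assertion is \eqref{rule}. Choose algebraic vectors with $\alpha_v\ne0$ at the finite places. The archimedean part of Tamagawa measure gives lattices rational covolume, so it has rational formal degrees by the proportionality principle. Now combine \eqref{II}, Proposition \ref{arch}, \eqref{cup}, and \eqref{CM} for $f_0$. The powers of $\PI$ cancel. So do the three normalizing terms in the definition of $q$, because the central characters have product $1$.
\end{proof}

\subsection{Eisenstein series}
For a padding of $\lambda$, fix a cuspidal parameter $\tau$ of rank $r$ with exponents $c_{v,j}$; it exists by Lemma \ref{glob} below. Put $\tau_s=\tau\otimes\|\det\|^s$ and $h_\tau(A,z)=[\,|L(z,\tau\times A^\vee)|^2]$. We always take $s$ larger than a constant depending on $n+2r$, so that the Eisenstein series, Euler products and zeta integrals below converge absolutely. The constant can be chosen uniformly because all data are tempered.

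\begin{prop}\label{eis}
Fix $\lambda$, a padding $\tilde\lambda$ with its $\tau$, a link $\tilde\lambda\to\lambda'$, and $e$. There is a constant $C$ such that for every non-vanishing pair $(A,B)$ whose types underlie $\lambda,\lambda'$, the distinguished pair has signed types $\lambda,\lambda'$ and satisfies
\[w(\pi)+w(\sigma^\vee)+\ell(A,B)+h_\tau(B,s+\half)-h_\tau(A,s+1)=C.\]
\end{prop}
\begin{proof}
The two entries of a block are adjacent in the list \eqref{rule} for $\tilde\lambda,\lambda'$. Removing them changes no other sign, which proves the first assertion. Write $V'\oplus\langle e\rangle$ as the sum of $V$ and $r$ hyperbolic planes. Let $G$ be its unitary group, and $P$ the parabolic subgroup with Levi factor $\GL_r\times U(V)$.

\emph{Step 1: the Eisenstein class.} Consider automorphic forms on $G$ with the generalized Hecke eigenvalues of $\tau_s\boxplus A\boxplus\tau_{-s}$. The summands of $A$ are distinct, and $\tau_{s-1}$ is not a summand of this sum. By the endoscopic classification and the Jacquet--Shalika theorem, the cuspidal support is therefore $\tau_s\otimes\pi'$, with $\pi'$ a descent of $A$ to $U(V)$. By \cite{Fr}, Eisenstein series and their derivatives identify this space with
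\[\textstyle\bigoplus_{\pi'}\Ind_P^G(\tau_s\otimes\pi'\otimes\C[\log\|\det\|]).\]
Take its cohomology with coefficients in $\W_{\tilde\lambda}^\vee$ in degree $\deg\tilde\lambda$. By Lemma \ref{ind}(1) there are no coboundaries, and only $\pi'_\infty=\pi_\lambda$ contributes. The Casimir operator acts on cohomology by a scalar, while its eigenvalue has non-zero derivative in $s$. So no derivative of an Eisenstein series occurs in a cocycle. By \cite{Su}, the Hecke eigenspace in coherent cohomology, which is defined over $\Qbar$, is $\bigoplus_{\pi'_f}\Ind(\tau_{s,f}\otimes\pi'_f)$. It is represented by Eisenstein series in the minimal $K$-type of $\pi_{\tilde\lambda}$.

We now use the theorem of Harris and Zucker \cite[\S\S3--4]{HZ} on the $P$-stratum of the toroidal boundary. Its cohomology is induced from a sum of tensor products of coherent cohomology of the Shimura variety of $U(V)$ and Betti cohomology of $\GL_r$. Restriction to it is given by the constant term, followed by the isomorphisms of Shapiro and Kostant, which involve only the real groups. It is rational for the coherent structure on the first factor and the Betti structure on the second, the latter twisted by a period of the center of $\GL_r$.

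The $\tau_s$-part of the constant term of $E(\phi)$ is $\phi$. So this part of the restriction is injective on our eigenspace, and a class is rational as soon as its image is (cf.\ \cite[\S5]{HZ}). Factor $\pi=\pi_\lambda\otimes\pi_f$ so that algebraic vectors in $\mu_\lambda\otimes\pi_f$ are arithmetic, and give $\tau_f$ the $\Qbar$-structure of its Whittaker model. We conclude that there is a non-zero multiple $\phi_\infty\in I(\pi_\lambda)$ of $u'\in\mu_{\tilde\lambda}$, depending only on the fixed data, such that $E(\phi_\infty\otimes\phi_f)$ is arithmetic for all algebraic $\phi_f$.

\emph{Step 2: its period.} The integral of $E(\phi)f'$ over $[U(V')]$ unfolds to the Bessel period of $(\pi,\sigma^\vee)$ \cite[\S4]{JZ}. Factor this period as $\mathcal B=\beta\prod_v\mathcal B_v$. For $v\in S$ normalize $\mathcal B_v$ by $|\mathcal B_v|^2=\alpha_v$, using algebraic local inner products, and outside $S$ let it be $1$ on the spherical vectors. Then
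\[\int_{[U(V')]}E(\phi)f'=\beta\,\frac{L(s+\half,\tau\times B^\vee)}{L(s+1,\tau\times A^\vee)L(2s+1,\tau,\mathrm{As}^\pm)}\prod_{v\in S}Z_v ,\]
where $Z_v$ is the local zeta integral formed with $\mathcal B_v$. By \eqref{II}, $[|\beta|^2]$ equals $w(\pi)+w(\sigma^\vee)+\ell(A,B)$ up to a term depending only on the types.

At a finite $v\in S$, take algebraic vectors with $\alpha_v\neq0$ and an algebraic section with small support in the open orbit. Then $Z_v$ is a non-zero algebraic multiple of the value of $\mathcal B_v$, so $|Z_v|^2\in\Qbar^\times$. At infinity, sections with small support show that $Z_\infty$ is a non-zero continuous invariant form on $I(\pi_\lambda)\otimes\pi_{\lambda'}^\vee$. By Lemma \ref{ind}(2) it is non-zero on $\pi_{\tilde\lambda}\otimes\pi_{\lambda'}^\vee$. By multiplicity one and Proposition \ref{arch}, it is non-zero on $\phi_\infty\otimes\bar u'$. This value depends only on the fixed data, up to an algebraic change of measures. The same holds for $[f_0(1)]$. The proposition now follows from \eqref{cup}.
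\end{proof}

\section{Auxiliary representations}
\begin{lem}\label{glob}
Fix a regular type of rank $m$ and a finite set $S$ of finite non-split places, containing those where $F$ or $\eta$ ramifies. Fix tempered local parameters of this rank and parity at $S$, not all with zero odd part. There are infinitely many cuspidal parameters of this type which have the same odd parts at $S$ and are unramified at the other non-split places.
\end{lem}
\begin{proof}
Twist so that the type is proper. A local parameter with non-zero odd part occurs on both hermitian spaces. So there is a totally definite space, split outside $S$, on which all the given ones occur. The odd part is constant on each component of the tempered dual. Apply the Plancherel density theorem \cite{Shin}, with a supercuspidal component at one split place and growing level at another. The base changes are cuspidal, hence tempered \cite{Car}.
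\end{proof}

A type of rank $m$ is \emph{spaced} if consecutive exponents differ by at least $2m$. Its discrete series are then integrable.

\begin{lem}\label{NV}
Let $D=\boxplus D_j$ be a parameter, and $t$ a spaced type of the opposite parity and of larger rank $m$. Let $x$ be a label of $D$ with sign vector $(\prod_{v|\infty}\varepsilon(D_{j,v}\otimes t_v^\vee))_j$. There are infinitely many cuspidal $B$ of type $t$ such that $(D,B)$ is non-vanishing and $x_v=\varepsilon(\,\cdot\otimes B_v^\vee)$ for all finite $v$. If $D$ is flexible, there is a fresh $B$ of type $t$ with $(D,B)$ non-vanishing.
\end{lem}
\begin{proof}
We use Poincar\'e series as in \cite{PS}. Twist so that $t$ is proper. Add fresh characters to $D$ until it has rank $m-1$, and extend $x$. The label and the distinguished archimedean pair define a cuspidal descent $\varrho$ of $D$ to some $H=U(V)$, and a discrete series of type $t$ of $G=U(V\oplus\langle1\rangle)$.

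Let $\Phi=\otimes\Phi_v$ be a function on $G(\A)$ of the following form. At infinity it is a $K$-finite coefficient of this discrete series. At one split place it is a supercuspidal coefficient, truncated by the valuation of the determinant. Elsewhere it is the characteristic function of a compact open subgroup. The local pairs are distinguished, so we can arrange that $\varrho(\bar\Phi|_H)\varphi\ne0$ for some $\varphi\in\varrho$. By real approximation, after a left translation of $\Phi$ by an element of $H(\A_f)$ we have $\int_{H(\A)}\Phi\bar\varphi\ne0$.

The series $\sum_{\gamma\in G(F^+)}\Phi(\gamma g)$ converges absolutely and boundedly to a cusp form. Its period against $\bar\varphi$ is
\[\sum_{\gamma\in G(F^+)/H(F^+)}\int_{H(\A)}\Phi(\gamma h)\bar\varphi(h)\,dh.\]
At a further split place $v_1$, where all data are unramified, shrink the support of $\Phi_{v_1}$ to the maximal compact subgroup of $H_{v_1}$. By dominated convergence the sum tends to the term $\gamma=1$, which is non-zero. So some cuspidal constituent has a non-zero period. Its base change $B$ is cuspidal and tempered, and \S\ref{GGP} gives the assertions. Varying the supercuspidal gives infinitely many $B$.

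For the last claim, choose a new inert place $v_2$ and a ramified conjugate self-dual supercuspidal parameter $B_{v_2}$ of the required sign (cf.\ \cite[\S4.2]{GHL}). Put $x_{v_2}=\varepsilon(\,\cdot\otimes B_{v_2}^\vee)$, correct the sign vector elsewhere by flexibility, and take for $\Phi_{v_2}$ a coefficient of the distinguished descent of $B_{v_2}$.
\end{proof}

A sum of characters is \emph{generic} if each summand has conductor exponent $2$ at an inert place, of large residue characteristic, at which the others are unramified.

\begin{lem}\label{chars}
Let $A$ be a generic sum of characters, possibly with one further character unramified at those inert places. For any type of the opposite parity there is a generic sum $B$ of fresh characters, of that type, with $(A,B)$ non-vanishing.
\end{lem}
\begin{proof}
We construct each summand $\chi'$ of $B$ separately. Its components at the non-split places can be prescribed if ramification at a split place is allowed. At an inert place, the root number of a conjugate-symplectic character is determined by the parity of its conductor exponent, and changes with it \cite{GGP}. At the place belonging to the summand $\chi_i$, give $\chi'$ conductor exponent $2$, and let $\chi_i/\chi'$ have exponent $1$ or $2$ as needed. This choice affects no other sign. Conductor exponent $1$ at a further inert place changes all the signs. So we can make all global root numbers $\varepsilon(\chi_i/\chi')$ equal to $1$.

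Let $p$ be a large prime which splits completely in $F$. The anticyclotomic Katz $p$-adic $L$-function of a self-dual character with root number $1$ is non-zero \cite[Theorem A]{Hs}. So the product of those of the $\chi_i/\chi'$ is non-zero at some finite order character. Twist $\chi'$ accordingly; this changes no conductor away from $p$.
\end{proof}

Call a padding of $\lambda$ \emph{remote} if at each place the blocks lie all below or all above the exponents of $\lambda$, and if first $r$, then $s$, and then the distances between the blocks and from $\lambda$ are chosen large. Its \emph{standard link} has $b_i=\tilde a_i-\half\tilde\delta_i$, the last entry being omitted for blocks below and the first for blocks above. The target consists of the $a_i-\half\delta_i$ and of $2r-1$ widely separated entries. We use the following observation repeatedly.
\begin{equation}\label{split}
\parbox{.85\textwidth}{The target, or what remains after removing a type formed from the $a_i-\half\delta_i$, is a sum of spaced types whose ranks are as large as we please.}
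\end{equation}
Indeed, put at most one of the $a_i-\half\delta_i$ into each summand at each place, and distribute the other entries. The same holds if one entry is moved within the range allowed in a link.

\section{Proof of the factorization}
\subsection{Independence of the finite components}
\begin{prop}\label{indep}
Let $A$ be coherent and proper, and let $\lambda$ be lower. Then $w(\pi)$ has the same value $w(A,\lambda)$ for all descents $\pi$ of $A$ with $\pi_\infty=\pi_\lambda$.
\end{prop}
\begin{proof}
Let $n$ be the rank of $A$. For a lower type $\kappa$ of any rank, let $\mathrm I(\kappa)$ be the assertion for all coherent parameters of that type whose odd parts have dimension at most $n$ at every finite place. Call lower types $\kappa_1,\kappa_2$, of ranks $n_1,n_2$, \emph{neighbours} if they have paddings linked, with the same $e$, to a common target. We require that this target be a sum of $k\ge2$ spaced types $t_i$ of ranks larger than $n_1+n_2$.

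\emph{Step 1: for neighbours, $\mathrm I(\kappa_2)$ implies $\mathrm I(\kappa_1)$, provided that $n_2\ge3n$ and $\kappa_2$ has at most $n$ ties at each place.}
Let $A_1$ be as in $\mathrm I(\kappa_1)$. Choose a generic sum $X$ of $n$ fresh characters whose exponents are taken from $\kappa_2$ and include one from each tie. The remaining type is regular of rank at least $2n$. By Lemma \ref{glob} it is the type of a cuspidal $A_0$ with the same odd parts as $A_1\boxplus X$. Then $A_2=A_0\boxplus X$ has the same odd parts as $A_1$. It is flexible: the sign of each character can be changed, and so can the product of all signs, since $A_1$ has a non-zero odd part somewhere.

The odd parts of $D=A_1\boxplus A_2$ vanish, so its sign vectors have product $1$. Conversely, every label of $A_1$ extends to $D$ with arbitrary signs on the summands of $X$, so all sign vectors of product $1$ occur. By \eqref{rule}, an even number of exponents of $D$ lies on either side of each entry of the target. Hence the sign vector required for $t_i$ in Lemma \ref{NV} has product $1$. The labels with this sign vector form a coset $Y_i$ of the group $Y$ of labels with trivial sign vector. For $x_i\in Y_i$ choose $B_i(x_i)$ by that lemma, all distinct, and put $B=\boxplus_iB_i(x_i)$.

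The distinguished pairs for $(A_1,B)$ and $(A_2,B)$ have the same second member, because the odd parts agree. Their first members $\pi_1(x),\pi_2(x)$ have the labels obtained by restricting $x=x_1\cdots x_k$. Subtracting the two instances of Proposition \ref{eis} gives
\[\Theta(x):=w(\pi_1(x))-w(\pi_2(x))=C'+\sum_i\theta_i(x_i),\qquad\theta_i(x_i)=\ell(A_2,B_i(x_i))-\ell(A_1,B_i(x_i)),\]
with $C'$ independent of the $x_i$. For $y\in Y$, multiplying either $x_1$ or $x_2$ by $y$ adds $\Theta(xy)-\Theta(x)$ to the right side. Multiplying both leaves $x$ unchanged, so $2(\Theta(xy)-\Theta(x))=0$. Thus $\Theta$ is constant. Every descent of $A_1$ of signed type $\kappa_1$ is some $\pi_1(x)$, which proves Step 1.

\emph{Step 2: reduction to holomorphic types.}
Adding further remote blocks and using \eqref{split}, we see that a type is a neighbour of its paddings by sufficiently wide blocks. Two lower types with the same signs which differ in a single exponent are also neighbours. Indeed, if that exponent has sign $+$, pad below and use for both the standard target of the type with the smaller exponent. For the sign $-$, pad above.

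So we may first pad $\lambda$ to rank $3n$, and then spread its exponents, raising them one at a time from the top. For regular types of rank at least $3n$, it follows that $\mathrm I$ depends only on the words of signs. It is also unchanged if $-+$ is inserted, at any position, into the word at every place. By \eqref{Serre} it is invariant under reversing all words, so the same holds for $+-$.

Insert $-+$ and then delete $+-$. At one place this can turn a subword $+-$ into $-+$, via $(+-)(-+)$. At the other places it can be made to change nothing, via $+(-+)$ or $(-+)-$. So we may assume that all words are $-\cdots-+\cdots+$, with very large gaps between the exponents.

Then $\pi$ is holomorphic. By the doubling method (\cite[Theorem 3.5.13]{H97}; \cite{GL} and \cite[\S3.3]{Lin} for CM-fields), for a suitable character $\chi$ and a critical point $s_0$ in the range of absolute convergence, $q(\pi)$ is determined by $[L(s_0,A\otimes\chi)]$, $\chi$, $s_0$ and $\pi_\infty$. So it does not depend on $\pi_f$ or $V$.
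\end{proof}

\subsection{Sums of characters}
For $A=\boxplus\chi_j$ put $y_v(A,t)=\sum_j\sgn(a_v(\chi_j)-t)\gamma_v(\chi_j)$. For a family of functions $y=(y_v)$ and a type $b$ we abbreviate $y(b)=\sum_{v,j}y_v(b_{v,j})$. By \eqref{CM}, a non-vanishing pair of sums of characters, of types $a,b$, satisfies
\begin{equation}\label{CML}\ell(A,B)=y(A,b)+y(B,a).\end{equation}

\begin{prop}\label{CMw}
If $A$ is a coherent, proper, generic sum of characters and $\lambda=(a,\delta)$ is lower, then $w(A,\lambda)=-y(A,a-\half\delta)$.
\end{prop}
\begin{proof}
Put $c(A,\lambda)=w(A,\lambda)+y(A,a-\half\delta)$. Call a lower type \emph{good} if $c$ vanishes for all generic $A$, and an upper type good if its dual is. Types of rank one are good by \eqref{CM}.

Note that $y_v(A^\vee,-t)=y_v(A,t)$. For regular $A$, the Asai value is $\PI^{dn}\prod_{i<j}L(1,\chi_i/\chi_j)$ up to $\Qbar^\times$. So \eqref{CM} gives $2\as(A)=y(A,a-\half\delta)+y(A,a+\half\delta)$. With \eqref{Serre} we get $c(A,\lambda)=-c(A^\vee,\lambda^\vee)$. Thus for regular types the two notions of goodness agree, and goodness is invariant under duality.

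In a link of the first kind, no exponent of $A$ separates $b_i$ from $a_i-\half\delta_i$, and no exponent of $B$ separates $a_i$ from $b_i+\half\delta_i$. The unpaired terms are $y_v(A,a_n-\half)=\gamma_v(A)$ and $y_v(B,a_n)=\gamma_v(B)$. For the second kind they have the opposite signs. Hence Proposition \ref{plain} and \eqref{CML} give $c(A,\lambda)+c(B^\vee,\lambda'^\vee)=0$. Given either of $A,B$, Lemma \ref{chars} supplies the other. So one end of a link is good if and only if the other is.

Every upper type is the target of a link of prescribed kinds. For the first kind, take $a_i=b_i-\half$ if $\delta_i=-$ and any $a_i\in(b_i,b_{i-1})$ if $\delta_i=+$, with $b_0=\infty$ and $b_n=-\infty$. Two upper types with the same signs which differ in one exponent of sign $+$ have a common source of this form. For the sign $-$, use the second kind. So goodness depends only on the words of signs. It is invariant under the operation
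\begin{enumerate}
\item[(I)] at every place, append $+$ or prepend $-$,
\end{enumerate}
and therefore, by duality, under
\begin{enumerate}
\item[(II)] at every place, append $-$ or prepend $+$.
\end{enumerate}
Append $-$ everywhere. Then, by the inverse of (II), delete the first sign where it is $+$, and the appended sign elsewhere. After finitely many repetitions every word begins with $-$, and the inverse of (I) lowers the rank. We conclude by induction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
A \emph{null pair} is a formal difference $\mathbf A=A-A'$ of coherent parameters of the same type, with $A\boxplus A'$ flexible. We extend $\ell$ and $h_\tau$ linearly to null pairs; non-vanishing then refers to all summands.

We use the following \emph{completion}. Suppose we are given a flexible parameter $D$, a coherent (or zero) parameter $A$ of the opposite parity, and a large interval. There is a sum $A_1$ of fresh cuspidal parameters, non-vanishing with $D$, such that $A\boxplus A_1$ is coherent and proper and has each point of the interval of its parity as a double exponent at each place. Indeed, place each missing exponent in a spaced type of large rank whose other entries are far away and distinct, and apply Lemma \ref{NV}. For any lower signing of $A\boxplus A_1$, the standard target contains twice every interior point of the opposite parity.

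\subsubsection*{Step 1: cross-ratios}
\emph{If $\mathbf A=A-A'$ and $\mathbf B=B-B'$ are non-vanishing null pairs of opposite parities, then $\ell(\mathbf A,\mathbf B)=0$.}

Complete $A$ by $A_1$, with $D=B\boxplus B'$, and take a remote padding. Its standard target contains the type of $B$. By \eqref{split} and Lemma \ref{NV}, the rest of the target is the type of a sum $B_1$ of fresh cuspidal parameters, non-vanishing with $A\boxplus A'\boxplus A_1$. Apply Propositions \ref{eis} and \ref{indep} to the four pairs formed from $A\boxplus A_1$, $A'\boxplus A_1$ and $B\boxplus B_1$, $B'\boxplus B_1$. The alternating sum of the four relations is $\ell(\mathbf A,\mathbf B)=0$.

\subsubsection*{Step 2: linearity}
\emph{For each null pair $\mathbf A$ there are functions $\phi_v(\mathbf A,\cdot)$ on the exponents of the opposite parity such that}
\begin{equation}\label{lin}\ell(\mathbf A,B)=\phi(\mathbf A,b)\end{equation}
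\emph{for every coherent $B$, of type $b$, non-vanishing with $\mathbf A$.}

For a spaced type $t$ of large rank, Lemma \ref{NV} provides such a $B$. By Step 1, comparing with a fresh choice, $\Lambda(t)=\ell(\mathbf A,B)$ depends only on $t$. Also by Step 1, $\sum\Lambda(t_i)=\sum\Lambda(t_j')$ whenever $\sum t_i=\sum t'_j$ and this sum has multiplicities at most $2$.

Apply this to two summands on each side. It shows that the change in $\Lambda$ caused by replacing an entry $x$ at $v$ by $x'$ is independent of the other entries and of the rank. So it has the form $\phi_v(x')-\phi_v(x)$. Spaced types of a given rank are connected by such replacements. Thus $\Lambda(t)-\phi(t)$ depends only on the rank. It is additive in the rank, hence linear, and we absorb it into one $\phi_v$.

For general $B$, add a far spaced type $t_0$ of very large rank, and write $b+t_0$ as a sum of spaced types of large rank. Step 1 then gives \eqref{lin}. The $\phi_v$ are unique up to constants with sum zero, which affect none of our formulas. They are additive in $\mathbf A$, and $\phi_v(\mathbf A^\vee,-t)=\phi_v(\mathbf A,t)$.

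Now let $A\boxplus A_1$ be coherent and proper, where $A_1$ is zero or a sum of fresh cuspidal parameters. Take a lower signing $\lambda$, a remote padding, and a link whose target, of type $b$, is as in \eqref{split}. Realize $b$ by Lemma \ref{NV}. Proposition \ref{eis} and \eqref{lin} give
\begin{equation}\label{diff}
w(A\boxplus A_1,\lambda)-w(A'\boxplus A_1,\lambda)=h_\tau(\mathbf A,s+1)-\phi(\mathbf A,b).
\end{equation}
Twist so that $A$ is proper, take $A_1=0$, give all simple exponents the sign $+$, and pad below. The entry of $b$ following a positive exponent can be moved through the whole gap below that exponent, and nothing else in \eqref{diff} changes. So $\phi_v(\mathbf A,\cdot)$ is constant on each gap between exponents and below the last one. By duality it is also constant above the first.

\subsubsection*{Step 3: the periods, and part (a)}
For coherent $A$, choose a generic sum $A'$ of fresh characters of the same type, and set
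\[[P_v(A,t)]=y_v(A,t):=y_v(A',t)+\phi_v(A-A',t).\]
If $A'\boxplus A''$ is a sum of characters as in Lemma \ref{chars}, test \eqref{lin} on characters and use \eqref{CML}. This gives $\phi(A'-A'')=y(A')-y(A'')$. Passing through a third choice, we see that $y(A)$ is independent of $A'$. It agrees with the earlier definition for generic sums and for single characters, and it is additive in $A$. Moreover $\phi(\mathbf A)=y(A)-y(A')$ for every null pair.

For non-vanishing coherent pairs put $\mathcal E(A,B)=\ell(A,B)-y(A,b)-y(B,a)$. This is bi-additive, and by \eqref{lin} it vanishes when either argument is a null pair. Given $(A,B)$, choose a generic sum $B'$ of fresh characters of the type of $B$. Choose fresh $A_0,A_1,\dots,A_k$ of spaced types, non-vanishing with $B\boxplus B'$, such that $A\boxplus A_0$ and $A_1\boxplus\dots\boxplus A_k$ form a null pair. By Lemma \ref{chars}, choose a generic $A_j'$ of the type of $A_j$, non-vanishing with $B'$. Then
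\[\mathcal E(A_j,B)=\mathcal E(A_j,B')=\mathcal E(A_j',B')=0\]
by \eqref{CML}. Hence $\mathcal E(A,B)=\sum_{j\ge1}\mathcal E(A_j,B)-\mathcal E(A_0,B)=0$, which is (a).

\subsubsection*{Step 4: part (b)}
Let $A$ be proper and let $\mathbf A=A-A'$ be as in Step 3. Put $\phi_-=\sum_v\phi_v(\mathbf A,-\infty)$. For a remote padding below, put $g=h_\tau(\mathbf A,s+1)-(2r-1)\phi_-$. By \eqref{diff} and Proposition \ref{CMw},
\[w(A,\lambda)+y(A,a-\half\delta)=g.\]
In particular $g$ does not depend on the padding. We show that $g=0$ by letting $A$ play the other role in Proposition \ref{eis}.

Let $A_1$ be a completion of the zero parameter of the opposite parity, with $D=A\boxplus A'$. Let $a_1$ be its type. Choose a lower signing and a remote padding below, with data $\tau,r,s$. Let $\lambda'=(b,\delta')$ be the standard target. As in Step 1, $b$ is the type of $B=A\boxplus B_1$ and of $B'=A'\boxplus B_1$, with $B_1$ a sum of fresh parameters, non-vanishing with $A_1$. Put $\Delta=w(B^\vee,\lambda'^\vee)-w(B'^\vee,\lambda'^\vee)$. Proposition \ref{eis} for $(A_1,B)$ and $(A_1,B')$ gives
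\[\Delta+\phi(\mathbf A,a_1)+h_\tau(\mathbf A,s+\half)=0.\]
The data $(\tau,s-\half)$ form a remote padding for $A$. So the last term is $g+(2r-1)\phi_-$.

On the other hand, apply \eqref{diff} to $B^\vee$ and $B'^\vee$ with a remote padding above. Negating its exponents gives a remote padding below for $A$, and $h_{\tau'^\vee}(\mathbf A^\vee,z)=h_{\tau'}(\mathbf A,z)$ for every $\tau'$. Therefore
\[\Delta=g-\phi(\mathbf A,b+\half\delta')=g-\phi(\mathbf A,a_1)-(2r-1)\phi_-,\]
since $b+\half\delta'$ consists of $a_1$ and $2r-1$ entries of blocks. The two equations give $2g=0$. This proves (b).

\subsubsection*{Step 5: part (c)}
We may assume that $A$ is regular, cuspidal and proper. Compare (b) with \eqref{CM} for two everywhere definite spaces which differ in sign at $v$ only. This gives $y_v(A,-\infty)-y_v(A,+\infty)=2\gamma_v(A)$. It remains to show that
\[z(A):=\textstyle\sum_v\big(y_v(A,-\infty)-\gamma_v(A)\big)\]
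vanishes, for then the constants with sum zero can be adjusted to give (c). In rank one $z(A)=0$ by Step 3.

Let $n\ge2$. Choose a new inert place $v_2$ and a ramified supercuspidal parameter of rank $n-1$ there. Let $(\pi_{v_2},\sigma_{v_2})$ be the distinguished pair for $e=1$. By flexibility, $\pi_{v_2}$ is a component of a descent $\pi$ to a totally positive space $V'\oplus\langle1\rangle$. The supercuspidal $\sigma_{v_2}$ is projective, so it embeds in $\pi_{v_2}$. Take $f\in\pi$ with $f_{v_2}$ in its image. By weak approximation, a translate of $f$ away from $v_2$ is non-zero on $[U(V')]$. A constituent of this restriction has a coherent cuspidal base change $B$, with $(A,B)$ non-vanishing. The types interlace, so they form a link with all signs $+$. Inserting (a) and (b) into Proposition \ref{plain} gives $z(A)=z(B)$, and we conclude by induction.\qed

\subsection{Proof of the corollaries}
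Let $\pi$ and $\pi^+$ be lower and upper descents of $A$ with the same signs at the simple exponents. Apply (b) to $\pi$ and to $(\pi^+)^\vee$, and use \eqref{Serre}:
\[q(\pi)=\as(A)-y(A,a-\half\delta),\qquad q(\pi^+)=-\as(A)+y(A,a+\half\delta).\]
Half the difference is $[\mathcal R(A)]$. In half the sum the double exponents cancel, leaving the product in Corollary \ref{fact}. If $A$ is regular we may take $\pi^+=\pi$, so $\mathcal R(A)\sim1$. The last formula of that corollary then follows from $P_v^{(0)}P_v^{(n)}\sim1$.

For Corollary \ref{noncrit}, note that $\mathcal R$ is unchanged by twisting with $\eta$, if one always uses the Asai $L$-function without a pole at $1$. The Asai value of $\Pi\boxplus\Pi'$ is the product of those of $\Pi$ and $\Pi'$ and of $L(1,\Pi\times\Pi'^\vee)$. The formula follows from $\mathcal R(\Pi)\sim\mathcal R(\Pi')\sim1$, the multiplicativity of $P_v$, and $\mathcal R(\Pi\boxplus\Pi')^2\sim Q(\pi)/Q(\pi^+)$.\qed

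\end{document}
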